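\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{Con}{Conjecture}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\PP{\mathbb P}
\def\Q{\mathcal Q}
\def\RR{\mathcal R}
\def\TT{\mathcal T}
\def\ee{\mathbf e}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}

\title[Energy profiles of H\"older Euler flows]{Energy profiles of H\"older solutions of the incompressible Euler equations and the Isett--Oh conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge2$, $0<\theta<1/3$ and $\theta^*=\frac{2\theta}{1-\theta}$. We show that the kinetic energy profiles of $C^\theta$ weak solutions of the Euler equations on $\T^n$ are exactly the nonnegative $C^{\theta^*}$ functions. Isett and Oh conjectured that the energy of a Baire typical $C^\theta$ solution has no regularity beyond the exponent $\theta^*$. We prove this in the space of all little H\"older solutions, and we disprove it in the space of all $C^\theta$ solutions. The latter space contains an open set of stationary flows, and every admissible profile that vanishes on no interval is the energy of one of its isolated points. The constructions rest on a convex integration scheme with a fixed ratio between consecutive scales, which loses nothing in the H\"older exponent.
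\end{abstract}

\maketitle

\noindent\textbf{Keywords:} Euler equations, energy profile, little H\"older spaces, convex integration, Baire category.

\smallskip\noindent{\sc MSC (2020): 35Q31, 35D30, 76B03, 26A21.}

\section{Introduction}

Let $n\ge2$, let $\T^n=\R^n/\Z^n$, and let $I$ be either $[0,T]$ or $\R$. We study the incompressible Euler equations
\begin{equation}\label{E}
\left\{\begin{array}{l}
\partial_t v+\diver(v\otimes v)+\nabla p=0\\
\diver v=0
\end{array}\right.\qquad\text{in }\T^n\times I.
\end{equation}
By a weak solution we mean a bounded, continuous, divergence free field $v$ with
\[
\int_I\int_{\T^n}(v\cdot\partial_t\psi+v\otimes v:\nabla\psi)\,dx\,dt=0
\]
for all smooth divergence free $\psi$ compactly supported in the interior of $\T^n\times I$. Its energy profile is $e_v(t)=\int_{\T^n}|v|^2(x,t)\,dx$. For $\theta\in(0,1)$ we denote by $C_\theta$ the complete metric space of weak solutions with
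\[
\|v\|_\theta:=\sup_{t\in I}\|v(\cdot,t)\|_{C^\theta(\T^n)}<\infty,
\]
with distance $\|u-v\|_\theta$. The space-time H\"older norm gives the same space and the same topology (Proposition \ref{p:time}).

As Onsager predicted, $e_v$ is constant when $\theta>1/3$ \cite{CET}, and need not be when $\theta<1/3$. The second statement was reached through the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS}, by Isett \cite{Is18} in three dimensions and by Giri and Radu \cite{GR} in two. Solutions with prescribed energy were then built in \cite{BDSV} and \cite{DLY}, respectively. Below the threshold the energy still has some regularity. Isett \cite{Is13} proved that
\begin{equation}\label{isett}
v\in C_\theta\quad\Longrightarrow\quad e_v\in C^{\theta^*}(I),\qquad\theta^*:=\frac{2\theta}{1-\theta},
\end{equation}
and suggested that nothing better holds generically. Let $Y_\theta$ be the set of $v\in C_\theta$ such that $e_v\notin W^{\theta^*+\eps,p}(J)$ for every $\eps>0$, every $p\ge1$ and every open interval $J\subset I$. Isett and Oh \cite{IO16,IO17} formulated the following statement, for $I=\R$.

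\begin{Con}
For every $\theta<1/3$ the set $Y_\theta$ is nonempty, and it is residual in $C_\theta$.
\end{Con}

They showed that, for $\theta<1/5$ and $\gamma>0$, every compactly supported nonnegative $e\in C^{\theta^*+\gamma}$ is the energy of a $C^\theta$ solution on $\R^3$. De Rosa and Tione \cite{DT} treated all $\theta<1/3$ on $\T^3\times[0,T]$, for strictly positive $e\in C^{\theta^*+\gamma}$. They also proved that $Y_\theta\cap X_\theta$ is residual in
\[
X_\theta:=\text{the closure in $C_\theta$ of }\bigcup_{\theta'>\theta}C_{\theta'} .
\]
To our knowledge these are the best results available; see also the recent account \cite{Dr}. The space $X_\theta$ is imposed by a loss of exponent in the iteration, and \cite[Section 6]{DT} leaves the problem open in the two natural spaces. One is $C_\theta$. The other is its closed subspace of little H\"older solutions,
\[
c_\theta:=\Big\{v\in C_\theta:\ \lim_{r\to0}\ \sup_{t\in I}\ \sup_{0<|x-y|\le r}\frac{|v(x,t)-v(y,t)|}{|x-y|^\theta}=0\Big\}.
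\]
We settle both cases, in every dimension.

Our first result is the converse of \eqref{isett}, with neither the extra regularity $\gamma$ nor strict positivity. Functions in $C^{\theta^*}(I)$ are understood to be bounded, and $c^{\theta^*}(I)$ is the little H\"older subspace.

\begin{theorem}\label{t:profile}
Let $\theta\in(0,1/3)$. A function $e:I\to\R$ is the energy of some $v\in C_\theta$ if and only if $e\ge0$ and $e\in C^{\theta^*}(I)$. In that case
\[
\inf\{\|v\|_\theta:\ v\in C_\theta,\ e_v=e\}\ \simeq\ \|e\|_0^{1/2}+[e]_{\theta^*}^{(1-\theta)/2},
\]
with constants depending only on $n$ and $\theta$. Similarly, $e$ is the energy of some $v\in c_\theta$ if and only if $e\ge0$ and $e\in c^{\theta^*}(I)$.
\end{theorem}

The second result proves the conjecture in $c_\theta$. In fact the energy inherits every typical property of little H\"older functions.

\begin{theorem}\label{t:baire}
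Let $\theta\in(0,1/3)$.
\begin{itemize}
\item[(i)] $C_\beta$ is dense in $c_\theta$ for every $\beta\in(\theta,1/3)$. In particular $X_\theta=c_\theta$.
\item[(ii)] If $\mathcal G$ is residual in $c^{\theta^*}(I)$, then $\{v\in c_\theta:e_v\in\mathcal G\}$ is residual in $c_\theta$.
\item[(iii)] $Y_\theta\cap c_\theta$ is residual in $c_\theta$. Moreover, if $\varpi:(0,\infty)\to(0,\infty)$ is continuous and $\varpi(r)=o(r^{\theta^*})$ as $r\to0$, then a residual set of $v\in c_\theta$ satisfies
\[
\limsup_{s\to t}\frac{|e_v(s)-e_v(t)|}{\varpi(|s-t|)}=\infty\qquad\text{for every }t\in I.
\]
\end{itemize}
\end{theorem}

In particular $Y_\theta\neq\emptyset$. The residuality part of the conjecture, as originally stated, is false: $Y_\theta$ is not even dense in $C_\theta$.

\begin{theorem}\label{t:shear}
Let $\theta\in(0,1)$, and let $u\in C_\theta$ be the stationary shear flow
\[
u(x)=\big(W(x_2)+\dots+W(x_n),0,\dots,0\big),\qquad W(s)=\sum_{i\ge0}2^{-i\theta}\cos(2\pi2^is).
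\]
Every $v\in C_\theta$ with $\|v-u\|_\theta<2$ is independent of time, and so has constant energy.
\end{theorem}

The failure is not confined to special flows. Let $\mathcal P_\theta$ be the set of nonnegative $e\in C^{\theta^*}(I)$ that do not vanish identically on any open interval. The next theorem determines all the typical properties of the energy in $C_\theta$.

\begin{theorem}\label{t:isolated}
Let $\theta\in(0,1/3)$. The energy profiles of the isolated points of $C_\theta$ are exactly the elements of $\mathcal P_\theta$. For any set $\mathcal G$ of functions on $I$, the set $\{v\in C_\theta:e_v\in\mathcal G\}$ is residual in $C_\theta$ if and only if $\mathcal P_\theta\subset\mathcal G$.
\end{theorem}

For instance, the solutions with strictly decreasing energy form a nonmeager subset of $C_\theta$.

The reason for this rigidity is that the fine structure of a solution is carried by its local velocity. This is the Taylor hypothesis, which was studied quantitatively in \cite{Is13}. If two solutions have different velocities at a point, their fine structures drift apart. When these structures saturate the $C^\theta$ bound, the drift has a definite cost in the $C^\theta$ distance, however small the difference of the velocities is.

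The constructions come from one inductive step, Proposition \ref{p:main}, whose constants do not depend on the scale at which it is applied. Schemes with exponentially growing frequencies that respect the scaling and Galilean symmetries were introduced in \cite{IO16} for $\theta<1/5$. The schemes of \cite{Is18,Is24,BDSV} reach $1/3$, but lose a logarithm or a small power of the frequency. We avoid such losses by means of Lemma \ref{l:B}, an estimate for the linearized equations that is uniform in the size of the torus.

Several other ingredients come from earlier work. The mollification step and the cutoffs with wavy boundaries are adapted from \cite{BDSV}. Evolving an antidivergence of the correction by a transport equation goes back to \cite{Is18}. Separating the directions of oscillation in time, at the price of a slow correction, is the idea of \cite{GR}; see also \cite{CL}. Absorbing errors by finitely many Picard steps goes back to K\"all\'en \cite{Ka}, and an iteration of this type fixes the energy in \cite{DLY}. Our proofs use only standard Littlewood--Paley and transport estimates.

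\section{Notation and main inductive proposition}

\subsection{Notation}
After rescaling we shall work on $\T^n_L=\R^n/L\Z^n$, with $L\ge1$ real. Functions on $\T^n_L$ are viewed as periodic functions on $\R^n$, the spatial mean is $\fint$, and $e_v=\fint|v|^2$. \emph{No constant in this paper depends on $L$.}

We write $\|f\|_0$, $[f]_s$ and $\|f\|_{N+s}$ for the usual spatial norms and seminorms, taken uniformly in time, and $\|f(t)\|_N$ for the norm of one time slice. We set
\[
\Delta_hf=f(\cdot+h)-f,\qquad [f]_{s,r}=\sup_{0<|h|\le r}|h|^{-s}\|\Delta_hf\|_0 .
\]
For functions of time alone, these symbols refer to the time variable. The standard basis is $\ee_1,\dots,\ee_n$, and $(\diver G)^i=\partial_kG^{ik}$.

Let $\PP$ be the Leray projector, and put
\[
\Q G=\PP\diver G,\qquad \RR f=\Delta^{-1}\big(\nabla\PP f+(\nabla\PP f)^T\big).
\]
The operator $\RR$ takes values in symmetric matrices, annihilates gradients, and satisfies $\Q\RR\diver G=\Q G$.

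Fix a radial $\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. For $j\in\Z$ let $S_j=\chi(2^{-j}D)$ and $P_j=S_j-S_{j-1}$. These are convolutions on $\R^n$, so the standard estimates \cite[Chapter 2]{BCD} hold uniformly in $L$. A smooth homogeneous multiplier of degree $m$ has norm $O(2^{jm})$ on bounded functions with spectrum in $\{2^{j-2}\le|\xi|\le2^{j+2}\}$. For $0<s<1$,
\begin{gather*}
\|P_jf\|_0+\|f-S_jf\|_0+2^{-j}\|\nabla S_jf\|_0\lesssim2^{-js}[f]_s,\\
\|f\|_s\simeq\|S_0f\|_0+\sup_{j\ge1}2^{js}\|P_jf\|_0 .
\end{gather*}
Since $\|P_j\Q G\|_0\lesssim\min\{2^j\|P_jG\|_0,\|P_j\diver G\|_0\}$, summing over $j$ gives
\begin{equation}\label{Q}
\|\Q G\|_N\lesssim\|G\|_{N+2},\qquad\|\Q G\|_s\lesssim\|G\|_0+\|\diver G\|_s\quad(0<s<1).
\end{equation}

Suppose that $(\partial_t+u\cdot\nabla)f=\mathcal Af+G$ on a time interval $J\ni t_0$ of length at most $1$. Differentiating and applying Gr\"onwall's lemma along characteristics, we get
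\begin{equation}\label{transport}
\|f\|_N\le C\Big(\|f(t_0)\|_N+\int_J\|G(t)\|_N\,dt\Big),
\end{equation}
where $C$ depends only on $n$, $N$ and bounds for $\|\nabla u\|_N$ and $\|\mathcal A\|_N$.

Fix a nonnegative $\varphi\in C_c^\infty(B_{1/2})$ of integral one. Let $v_\ell=v*\varphi_\ell$ be the spatial mollification at scale $\ell$, and let
\[
\mathcal C_\ell(v):=v_\ell\otimes v_\ell-(v\otimes v)_\ell=-\frac12\iint\varphi_\ell(\cdot-y)\varphi_\ell(\cdot-y')\,(v(y)-v(y'))^{\otimes2}\,dy\,dy' .
\]
With $\kappa=[v]_{s,\ell}\,\ell^s$, we have as in \cite{CET}
\begin{equation}\label{moll}
\begin{gathered}
\|v-v_\ell\|_0\le\kappa,\qquad0\le e_v-e_{v_\ell}\le\kappa^2,\qquad\|\mathcal C_\ell(v)\|_0\le\kappa^2,\\
\|\nabla^{N+1}v_\ell\|_0\lesssim\ell^{-N-1}\kappa,\qquad\|\nabla^N\mathcal C_\ell(v)\|_0\lesssim\ell^{-N}\kappa^2 .
\end{gathered}
\end{equation}

\subsection{Inductive proposition}
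An \emph{Euler--Reynolds pair} $(v,R)$ consists of a bounded continuous vector field $v$ and a bounded measurable symmetric matrix field $R$ such that, in distributions,
\begin{equation}\label{ER}
\partial_tv+\Q(v\otimes v)=\Q R,\qquad\diver v=0 .
\end{equation}
Statements about stresses and time derivatives are meant for almost every time. Weak solutions correspond to $R=0$. The mean $\fint v$ is constant in time, and $(v_\ell,R_\ell+\mathcal C_\ell(v))$ is again an Euler--Reynolds pair. If $v$ is smooth in space, then
\begin{equation}\label{energyid}
\frac d{dt}e_v=-2\fint\nabla v:R .
\end{equation}

Given $\sigma\in(0,1)$, $M\ge1$ and $e:I\to[0,\infty)$, we call a pair \emph{$(\ell,U)$-admissible} if
\begin{gather}
[v]_\sigma\le U\ell^{-\sigma},\qquad\|R\|_0\le U^2,\label{A1}\\
\min\{e(t),MU^2\}\le e(t)-e_v(t)\le4MU^2\qquad\text{for all }t\in I.\label{A2}
\end{gather}
Here $\ell$ is a length and $U$ is a velocity, so $\ell/U$ is a time.

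\begin{prop}\label{p:main}
Let $0<\beta<1/3$. There are $\sigma\in(\beta,1)$ and $M,\Lambda,K_0\ge1$, depending only on $n$ and $\beta$, for which the following holds. Let
\[
K\ge K_0,\qquad0<\ell\le1,\qquad U>0,\qquad\ell/U\le|I|,\qquad K^{-\beta}U\le U'\le U/5,
\]
and let $e:I\to[0,\infty)$ satisfy
\begin{equation}\label{osc}
|e(t)-e(s)|\le U^2/K\qquad\text{whenever }|t-s|\le\ell/U .
\end{equation}
Then for every $(\ell,U)$-admissible pair $(v,R)$ on $\T^n\times I$ there is an $(\ell/K,U')$-admissible pair $(v',R')$ with
\begin{equation}\label{close}
\|v'-v\|_0\le\Lambda U .
\end{equation}
In addition, if $e(t)\ge MU^2$, $x\in\R^n$ and $\zeta\in\R^n\setminus\{0\}$, then there are $x'\in\R^n$, $t'\in I$ and $h\in\R\zeta$ such that
\begin{equation}\label{nondeg}
|x'-x|\le\ell,\qquad|t'-t|\le\ell/U,\qquad|h|\le\ell,\qquad|\Delta_h\Delta_hv'(x',t')|\ge3U .
\end{equation}
\end{prop}

The essential point is that $K_0$ does not depend on $\ell$, $U$ or $\|v\|_0$. The lower bound \eqref{nondeg} is needed only for Theorem \ref{t:isolated}.

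\section{Proof of the main theorems}

\subsection{The iteration}
Fix $0<\theta<\beta<1/3$ and the constants of Proposition \ref{p:main}. Fix also $K\ge K_0$ with $K^\theta\ge5\Lambda$. In this section constants may depend on $n$, $\theta$, $\beta$ and $K$.

\begin{prop}\label{p:iter}
Let $\ell\in(0,1]$, $\omega>0$ and $U=\omega\ell^\theta$, with $\ell/U\le|I|$. Let $e\in C^{\theta^*}(I)$ be nonnegative, with
\begin{equation}\label{cond}
K[e]_{\theta^*,\,\ell^{1-\theta}/\omega}\le\omega^{2+\theta^*},
\end{equation}
and let $(v_0,R_0)$ be $(\ell,U)$-admissible. Then there is $v\in C_\theta$ with $e_v=e$ and $\|v-v_0\|_\theta\lesssim\omega$. Any one of the following can be arranged as well.
\begin{itemize}
\item[(a)] If $e\in c^{\theta^*}(I)$, then $v\in c_\theta$.
\item[(b)] If $e$ is Lipschitz, then $v\in C_\beta$.
\item[(c)] Put $\ell_q=K^{-q}\ell$. If $e(t_0)>0$, $x_0\in\R^n$ and $\zeta\ne0$, then there are $(x_q,t_q)\to(x_0,t_0)$ and $h_q\in\R\zeta$ with $|h_q|\le\ell_q$ such that $|\Delta_{h_q}\Delta_{h_q}v(x_q,t_q)|\ge2\omega\ell_q^\theta$ for all large $q$.
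\end{itemize}
\end{prop}

\begin{proof}
Consider any sequence with $\omega_0=\omega$ and $\omega_{q+1}\in\{\omega_q,K^{\theta-\beta}\omega_q\}$ that satisfies
\begin{equation}\label{condq}
K[e]_{\theta^*,\,\ell_q^{1-\theta}/\omega_q}\le\omega_q^{2+\theta^*}\qquad\text{for all }q.
\end{equation}
The choice $\omega_{q+1}=\omega_q$ always preserves \eqref{condq}, so such sequences exist. Put $U_q=\omega_q\ell_q^\theta$. Then $K^{-\beta}\le U_{q+1}/U_q\le1/5$, the times $\ell_q/U_q$ decrease, and \eqref{condq} implies \eqref{osc} for $(\ell_q,U_q)$.

Proposition \ref{p:main} yields $(\ell_q,U_q)$-admissible pairs $(v_q,R_q)$ with $\|v_{q+1}-v_q\|_0\le\Lambda U_q$. Hence $v_q$ converges uniformly to a field $v$, with
\begin{equation}\label{tail}
\|v-v_q\|_0\le\tfrac54\Lambda U_q .
\end{equation}
By \eqref{A1} and \eqref{A2}, $v$ is a weak solution and $e_v=e$. If $\ell_{q+1}<|h|\le\ell_q$, then
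\begin{equation}\label{incr}
\|\Delta_hv\|_0\le[v_q]_\sigma|h|^\sigma+2\|v-v_q\|_0\lesssim U_q\lesssim\omega_q|h|^\theta .
\end{equation}
For $|h|\le\ell$ we also have $\|\Delta_hv_0\|_0\le U(|h|/\ell)^\sigma\le\omega|h|^\theta$. For $|h|\ge\ell$ we have $\|\Delta_h(v-v_0)\|_0\lesssim U\le\omega|h|^\theta$. Therefore $\|v-v_0\|_\theta\lesssim\omega$, and $v\in C_\theta$.

For (a) and (b), take the smaller value of $\omega_{q+1}$ whenever \eqref{condq} permits it. Suppose $e\in c^{\theta^*}(I)$. If $\omega_q$ were eventually constant, the smaller value would be permitted for large $q$, a contradiction. So $\omega_q\to0$, and \eqref{incr} gives (a).

If $e$ is Lipschitz, then $[e]_{\theta^*,r}\le C_er^{1-\theta^*}$, so the inequality in \eqref{condq} holds as soon as $\omega_q^3\ge KC_e\ell_q^{1-3\theta}$. Both candidates for $\omega_q$ are at least $\omega(\ell_q/\ell)^{\beta-\theta}$, and $3(\beta-\theta)<1-3\theta$. Thus the smaller value is taken for all large $q$. It follows that $U_q=O(\ell_q^\beta)$, and \eqref{incr} gives (b).

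For (c), take $\omega_q\equiv\omega$. For large $q$ we have $e(t_0)\ge MU_q^2$, so \eqref{nondeg} applies to $v_{q+1}$. By \eqref{tail}, replacing $v_{q+1}$ with $v$ changes the second difference by at most $5\Lambda K^{-\theta}U_q\le U_q$.
\end{proof}

\subsection{Proof of Theorem \ref{t:profile}}
The necessity of the conditions, and the lower bound for $\|v\|_\theta$, follow from Proposition \ref{p:energy}.

For the converse we may assume $e\not\equiv0$. We may also assume $I=\R$, after extending $e$ by constants. Take $\beta=(\theta+1/3)/2$ and
\[
\ell=1,\qquad\omega=\|e\|_0^{1/2}+(K[e]_{\theta^*})^{(1-\theta)/2}.
\]
Since $2+\theta^*=2/(1-\theta)$, condition \eqref{cond} holds. The pair $(0,0)$ is $(1,\omega)$-admissible. Proposition \ref{p:iter}, with (a) in the little H\"older case, gives the solution and the upper bound. \qed

\subsection{Proof of Theorem \ref{t:baire}}
Fix $\beta\in(\theta,1/3)$, $u\in c_\theta$ and $\omega>0$. We first check that, as $\ell\to0$,
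\begin{equation}\label{little}
\|u-u_\ell\|_\theta\to0,\qquad\ell^{\sigma-\theta}[u_\ell]_\sigma\to0,\qquad\ell^{-2\theta}\big(\|\mathcal C_\ell(u)\|_0+\|e_u-e_{u_\ell}\|_0\big)\to0 .
\end{equation}
The last limit is immediate from \eqref{moll}. Treating $|h|\le\ell$ and $|h|>\ell$ separately, we find $[u-u_\ell]_\theta\le2[u]_{\theta,\ell}$, which gives the first. For the second, use the gradient bound in \eqref{moll} when $|h|\le\ell$, and $\|\Delta_hu_\ell\|_0\le\|\Delta_hu\|_0$ when $\ell<|h|\le\sqrt\ell$ or $|h|>\sqrt\ell$. The result is
\[
\ell^{\sigma-\theta}[u_\ell]_\sigma\lesssim[u]_{\theta,\sqrt\ell}+\ell^{(\sigma-\theta)/2}[u]_\theta\to0 .
\]

By Proposition \ref{p:energy}, $e_u\in c^{\theta^*}(I)$. We can therefore fix $\ell\le1$ so small that, with $U=\omega\ell^\theta$, the pair $(u_\ell,\mathcal C_\ell(u))$ satisfies \eqref{A1} and
\[
\|u-u_\ell\|_\theta\le\omega,\quad0\le e_u-e_{u_\ell}\le U^2,\quad\ell/U\le|I|,\quad2K[e_u]_{\theta^*,\,\ell/U}\le\omega^{2+\theta^*}.
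\]
Consider the nonempty open set
\[
\mathcal O=\big\{e\in c^{\theta^*}(I):\ \|e-e_u-2MU^2\|_0<MU^2,\quad2K[e-e_u]_{\theta^*}<\omega^{2+\theta^*}\big\}.
\]
Every $e\in\mathcal O$ satisfies \eqref{cond} and $MU^2\le e-e_{u_\ell}\le4MU^2$. By Proposition \ref{p:iter}(a), every $e\in\mathcal O$ is then the energy of some $v\in c_\theta$ with $\|v-u\|_\theta\le C\omega$, where $C$ is independent of $\omega$.

Bounded Lipschitz functions are dense in $c^{\theta^*}(I)$, so $\mathcal O$ contains one. For that profile we can take $v\in C_\beta$, by Proposition \ref{p:iter}(b). Hence $C_\beta$ is dense in $c_\theta$. The inclusion $X_\theta\subset c_\theta$ is clear, and (i) follows.

We have also shown that the map $c_\theta\ni v\mapsto e_v\in c^{\theta^*}(I)$ sends each nonempty open set to a set with nonempty interior. The map is continuous by Proposition \ref{p:energy}. So the preimage of a closed set with empty interior is closed and has empty interior. This proves (ii).

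For (iii), let $m\in\N$, let $s\in(\theta^*,1)$ be rational, and let $J\subset I$ be a bounded open interval with rational endpoints. Define
\begin{align*}
\mathcal F_{m,s,J}&=\Big\{f\in c^{\theta^*}(I):\ \int_J\!\int_J\frac{|f(t)-f(t')|}{|t-t'|^{1+s}}\,dt\,dt'\le m\Big\},\\
\mathcal F_m&=\big\{f\in c^{\theta^*}(I):\ \text{for some }t\in I\cap[-m,m],\\
&\hspace{2.6cm}|f(t')-f(t)|\le m\varpi(|t'-t|)\text{ for all $t'\in I$ with }0<|t'-t|<1/m\big\}.
\end{align*}
These sets are closed, by Fatou's lemma and by compactness respectively.

If $f$ is bounded and Lipschitz, then $f_k=f+\eps k^{-\theta^*}\sin(kt)$ lies within $C\eps$ of $f$ in $C^{\theta^*}$. Its $W^{s,1}(J)$ seminorm grows like $k^{s-\theta^*}$. Within distance $2\pi/k$ of any time it oscillates by at least $\eps k^{-\theta^*}-O(1/k)$. So for large $k$ it belongs to neither $\mathcal F_{m,s,J}$ nor $\mathcal F_m$, and these sets have empty interior.

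On bounded intervals $W^{\theta^*+\eps,p}\subset W^{s,1}$ whenever $s<\theta^*+\eps$. We conclude by applying (ii) to the complement of the union of all the sets above. \qed

\subsection{Proof of Theorem \ref{t:shear}}
The following lemma is the source of rigidity.

\begin{lemma}\label{l:rigid}
Let $\theta\in(0,1)$ and $u,v\in C_\theta$. Let $t_0$ be interior to $I$, and suppose $\zeta:=v(x_0,t_0)-u(x_0,t_0)\ne0$. If $(x_j,t_j)\to(x_0,t_0)$, $r_j\downarrow0$, $h_j\in\R\zeta$, $|h_j|=O(r_j)$ and $|h'_j|\le r_j$, then
\[
\limsup_{j\to\infty}r_j^{-\theta}\,|\Delta_{h_j}\Delta_{h'_j}u(x_j,t_j)|\le2[u-v]_\theta .
\]
\end{lemma}

\begin{proof}
Pass to a subsequence that realizes the $\limsup$ and along which $h_j/r_j\to s_0\zeta$ and $h'_j/r_j\to h'$, with $|h'|\le1$. Put
\[
u_j(y,s)=r_j^{-\theta}\big(u(x_j+r_jy,\,t_j+r_js)-u(x_j,t_j)\big),
\]
and define $v_j$ in the same way. By Proposition \ref{p:time} these fields have uniformly bounded space-time H\"older seminorms. Along a further subsequence they converge locally uniformly on $\R^n\times\R$ to divergence free fields $\bar u$ and $\bar v$, with $[\bar u-\bar v]_\theta\le\eps:=[u-v]_\theta$.

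By \eqref{E}, the distribution
\[
\partial_su_j+u(x_j,t_j)\cdot\nabla u_j+r_j^\theta\diver(u_j\otimes u_j)
\]
is curl free. Hence so is $\partial_s\bar u+c\cdot\nabla\bar u$, where $c=u(x_0,t_0)$. For each $s$, the field $y\mapsto\bar u(y+cs,s)-\bar u(y,0)$ is therefore curl free and divergence free. It is thus harmonic, and it grows sublinearly, so it is constant. The same argument applies to $\bar v$, with $c+\zeta$ in place of $c$. Consequently
\[
\Delta_{h'}\bar u(y,s)=\Delta_{h'}\bar u(y-cs,0),\qquad\Delta_{h'}\bar v(y,s)=\Delta_{h'}\bar v(y-(c+\zeta)s,0).
\]
Now $|\Delta_{h'}(\bar u-\bar v)|\le\eps$ everywhere. At the point $((c+\zeta)s,s)$ this reads
\[
|\Delta_{h'}\bar u(s\zeta,0)-\Delta_{h'}\bar v(0,0)|\le\eps .
\]
Comparing $s=s_0$ with $s=0$, we obtain $|\Delta_{s_0\zeta}\Delta_{h'}\bar u(0,0)|\le2\eps$, which is the claim.
\end{proof}

Let $u$ and $v$ be as in Theorem \ref{t:shear}. Suppose that $v^k\not\equiv0$ for some $k\ge2$. By continuity, $v^k(x_0,t_0)\ne0$ at a point where $t_0$ is interior and $s:=(x_0)_k\in2^{-m}\Z$ for some $m\in\N$. Let $\zeta=v(x_0,t_0)-u(x_0)$, so that $\zeta_k\ne0$, and take
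\[
r_j=2^{-j-1},\qquad h'_j=r_j\ee_k,\qquad h_j=r_j\zeta/\zeta_k,\qquad x_j=x_0-r_j\ee_k,\qquad t_j=t_0 .
\]
Then
\[
\Delta_{h_j}\Delta_{h'_j}u^1(x_j)=W(s+r_j)-2W(s)+W(s-r_j)=2\sum_{i\ge0}2^{-i\theta}\big(\cos(2\pi2^ir_j)-1\big)\cos(2\pi2^is).
\]
The terms with $i<m$ are $O(r_j^2)$, and those with $i\ge m$ are nonpositive. For $j\ge m$ the term $i=j$ contributes $-4\cdot2^{-j\theta}\le-4r_j^\theta$. Lemma \ref{l:rigid} now gives $[u-v]_\theta\ge2$, a contradiction.

Thus $v=v^1\ee_1$. Incompressibility gives $\partial_1v^1=0$, so $\diver(v\otimes v)=0$ and $\partial_tv=0$. \qed

\subsection{Proof of Theorem \ref{t:isolated}}
Let $e\in\mathcal P_\theta$. Construct $u\in C_\theta$ with $e_u=e$ as in the proof of Theorem \ref{t:profile}, using option (c) of Proposition \ref{p:iter}. Let $v\in C_\theta$ be different from $u$. Since $\{e>0\}$ is dense, the two fields differ at some $(x_0,t_0)$ with $t_0$ interior and $e(t_0)>0$. Property (c) and Lemma \ref{l:rigid}, with $r_q=\ell_q$ and $h'_q=h_q$, give $[u-v]_\theta\ge\omega$. So $u$ is isolated.

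Next, let $J\subset I$ be an open interval and let $\mathcal Z_J$ be the closed set of $v\in C_\theta$ that vanish for $t\in J$. Theorem \ref{t:profile} provides nonzero solutions $w$ with compact time support in $J$ and arbitrarily small norm. If $v\in\mathcal Z_J$, then $v+w\in C_\theta\setminus\mathcal Z_J$. So $\mathcal Z_J$ has empty interior, and in particular contains no isolated point of $C_\theta$. With \eqref{isett}, this proves the first assertion.

Letting $J$ range over intervals with rational endpoints, we see that $\{v:e_v\in\mathcal P_\theta\}$ is residual. Conversely, a residual set contains every isolated point. This proves the second assertion. \qed

\section{Proof of Proposition \ref{p:main}}\label{s:main}

\subsection{Parameters and rescaling}
Since $\beta<1/3$, we can fix $\sigma\in(\beta,1)$ with $\beta<\sigma/(2\sigma+1)$. Define $\alpha\in(0,1/3)$, $\lambda$ and $\delta$ by
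\[
3\alpha=1-\beta\,\frac{2\sigma+1}{\sigma},\qquad K=\lambda^{1+\frac1{2\sigma}},\qquad\delta=(U'/U)^2 .
\]
Then $K^{-2\beta}=\lambda^{3\alpha-1}$, and so
\begin{equation}\label{param}
K^{-1}\le\lambda^{-1},\qquad\lambda^{3\alpha-1}\le\delta\le\frac1{25},\qquad\delta^{1/2}K^\sigma\ge\lambda^{\sigma+3\alpha/2}.
\end{equation}
The constant $M$ will be fixed in Section \ref{s:slow} and depends only on $n$. From now on, implicit constants depend only on $n$, $\beta$, $M$ and the order of the norm. We take $\lambda$, equivalently $K$, large in terms of finitely many of them.

Replace $v$, $R$ and $e$ with
\[
U^{-1}v(\ell x,\ell t/U),\qquad U^{-2}R(\ell x,\ell t/U),\qquad U^{-2}e(\ell t/U).
\]
This reduces the proposition to the case $\ell=U=1$, on $\T^n_L$ with $L=1/\ell$, and on a time interval of length at least $1$, which we still call $I$. We must find a pair $(v',R')$ satisfying \eqref{nondeg} and
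\begin{equation}\label{goal}
\|v'-v\|_0\lesssim1,\qquad[v']_\sigma\le\delta^{1/2}K^\sigma,\qquad\|R'\|_0\le\delta,\qquad\min\{e,M\delta\}\le e-e_{v'}\le4M\delta .
\end{equation}

Let $v_\star=v*\varphi$ and $R_\star=R*\varphi+\mathcal C_1(v)$. This is an Euler--Reynolds pair, and by \eqref{moll}
\begin{equation}\label{star}
\|v-v_\star\|_0\le1,\quad[v_\star]_\sigma\le1,\quad\|R_\star\|_0\le2,\quad0\le e_v-e_{v_\star}\le1,\quad\|\nabla v_\star\|_N+\|R_\star\|_N\lesssim1 .
\end{equation}
We have no bound on $\|v_\star\|_0$, and shall not need one.

\subsection{Time windows}
Divide $I$ into closed windows $[t_i,t_{i+1}]$ of a common length $\tau\in[\lambda^{-\alpha}/2,\lambda^{-\alpha}]$. Fix $\mu\in\frac{2\pi}L\N$ with $\lambda\le\mu\le\lambda+2\pi$, and set
\[
\Sigma(x)=\sqrt2\sin(\mu x_2)\,\ee_1,\qquad a_i=\big(e(t_i)-e_{v_\star}(t_i)-2M\delta\big)_+^{1/2}.
\]
We construct $(v',R')$ separately on each window, with the end values
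\begin{equation}\label{ends}
v'(\cdot,t_i)=v_\star(\cdot,t_i)+a_i\Sigma .
\end{equation}
The pieces of $v'$ then join continuously, so \eqref{ER} holds on the whole of $I$.

Call a window \emph{active} if $e\ge M/2$ throughout it, and \emph{quiet} otherwise. By \eqref{osc}, a window containing a time with $e(t)\ge M$ is active. Hence \eqref{nondeg} concerns only active windows.

On a quiet window $e<M$, so \eqref{A2} forces $v=v_\star=0$ there. Let $a(t)$ be the affine function with end values $a_i$ and $a_{i+1}$, and set
\[
v'=a\Sigma,\qquad R'=-\sqrt2\,\mu^{-1}\dot a\,\cos(\mu x_2)\,(\ee_1\otimes\ee_2+\ee_2\otimes\ee_1).
\]
This solves \eqref{ER} and satisfies \eqref{ends}. We have $\|v'\|_0\lesssim1$, $[v']_\sigma\lesssim\lambda^\sigma$ and $\|R'\|_0\lesssim\lambda^{\alpha-1}$. Also $e_{v'}=a^2$ lies between $a_i^2$ and $a_{i+1}^2$, so $|e_{v'}-(e-2M\delta)_+|\le1/K$.

If $a\equiv0$, then $e-e_{v'}=e\le2M\delta+1/K$. Otherwise $e\ge2M\delta-1/K$ on the window, and $|e-e_{v'}-2M\delta|\le2/K$. In both cases \eqref{goal} follows from \eqref{param}.

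On an active window, \eqref{A2} gives
\begin{equation}\label{gap}
M/2\le e-e_v\le4M .
\end{equation}
The next lemma is proved in Section \ref{s:pert}.

\begin{lemma}\label{l:active}
On each active window there is an Euler--Reynolds pair $(v',R')$ that satisfies \eqref{ends} at both ends, satisfies \eqref{nondeg} with $\ell=U=1$, and obeys
\[
\|v'-v_\star\|_0\lesssim1,\qquad[v']_\sigma\lesssim\lambda^\sigma,\qquad\|R'\|_0\lesssim\lambda^{2\alpha-1},\qquad|e-e_{v'}-2M\delta|\lesssim\lambda^{\alpha-1}.
\]
\end{lemma}

By \eqref{param} and \eqref{star}, these bounds imply \eqref{goal} for large $\lambda$. This proves Proposition \ref{p:main}. \qed

\section{Perturbation}\label{s:pert}

We prove Lemma \ref{l:active} on a window that we translate to $J=[0,\tau]$. The new velocity will be $v_\star+y+w$. The slow correction $y$ has size $\tau$. It turns the stress into one that can be cancelled, at each point, by a single plane wave. The fast oscillation $w$ consists of these waves.

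\subsection{The linearized equations}
Both corrections will have the form $\Q z$ with $z$ symmetric. The next lemma expresses their interaction with the background as a stress. Its constant does not depend on $L$, and it involves no bound on $\|u\|_0$.

\begin{lemma}\label{l:B}
There is a bilinear map $B$, defined for smooth divergence free $u$ and smooth symmetric $z$ on $\T^n_L$ and with symmetric values, such that
\[
\Q B(u,z)=\Q\,\mathcal S(u,z),\qquad\text{where }\ \mathcal S(u,z):=u\cdot\nabla z-u\otimes\Q z-\Q z\otimes u .
\]
For $N\ge0$ and $0<s\le1$ it satisfies
\begin{equation}\label{Best}
\|B(u,z)\|_N\le C(n,N,s,\sigma)\,\big([u]_\sigma+\|\nabla u\|_N\big)\,\|z\|_{N+s}.
\end{equation}
\end{lemma}

\begin{proof}
For $j\in\Z$ put $z_j=P_jz$, $u_j^-=S_{j-3}u$ and $u_j^+=u-u_j^-$. Define
\[
B(u,z)=\sum_{j\in\Z}\Big(\mathcal S(u_j^+,z_j)+\RR\diver\mathcal S(u_j^-,z_j)\Big).
\]
The mean of $z$ does not contribute to $\mathcal S(u,z)$, so the identity follows from $\Q\RR\diver=\Q$.

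To prove \eqref{Best}, normalize $[u]_\sigma+\|\nabla u\|_N=1$ and put $\gamma_j=\min\{1,2^{j(1-\sigma)}\}$. Then
\[
2^j\|u_j^+\|_0+\|\nabla u_j^-\|_0\lesssim\gamma_j,\qquad\|\nabla u_j^+\|_N\lesssim1 .
\]
Each derivative on $z_j$, and the operator $\Q$, costs a factor $2^j$. Since $2^j\le\gamma_j$ for $j\le0$, the Leibniz rule gives
\begin{equation}\label{piece}
\|\mathcal S(u_j^+,z_j)\|_N\lesssim\gamma_j(1+2^{jN})\|z_j\|_0 .
\end{equation}

For the second term write $\diver z_j=y_j+\nabla\pi_j$, with $y_j=\Q z_j$. Abbreviating $u^-=u_j^-$, we compute
\[
\big(\diver\mathcal S(u^-,z_j)\big)^i=\partial_i(u^-\cdot\nabla\pi_j)+\big[\partial_ku^-\cdot\nabla z_j^{ik}-\partial_iu^-\cdot\nabla\pi_j-y_j\cdot\nabla(u^-)^i\big].
\]
The operator $\RR$ annihilates the gradient. The bracket has spectrum in $\{2^{j-2}\le|\xi|\le2^{j+2}\}$ and is $O(\gamma_j2^j\|z_j\|_0)$. Since $\RR$ has degree $-1$, the term $\RR\diver\mathcal S(u_j^-,z_j)$ also obeys the bound in \eqref{piece}.

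Finally $\|z_j\|_0\lesssim\min\{1,2^{-j(N+s)}\}\|z\|_{N+s}$. The series converges at $-\infty$ because $\sigma<1$, and at $+\infty$ because $s>0$.
\end{proof}

Let $(u,R)$ be an Euler--Reynolds pair and $z$ a symmetric field, with $u$ and $z$ smooth in space and Lipschitz in time. Expanding \eqref{ER} and using the lemma, we see that $u+\Q z$ solves \eqref{ER} with stress
\begin{equation}\label{newstress}
R+(\partial_t+u\cdot\nabla)z-B(u,z)+\Q z\otimes\Q z .
\end{equation}

\subsection{Directions and cutoffs}
Let $d=n(n+1)/2$, and let $k_1,\dots,k_d$ list the vectors $\ee_i$ and $\ee_i+\ee_l$, $i<l$. The matrices $k_\nu\otimes k_\nu$ form a basis of the symmetric matrices. Put also $k_0=k_{d+1}=\ee_1$. To each $k_\nu$ we attach an integer vector $\xi_\nu\perp k_\nu$. It is $\ee_{i+1}$ if $k_\nu=\ee_i$, with $\ee_{n+1}:=\ee_1$, and it is $\ee_i-\ee_l$ if $k_\nu=\ee_i+\ee_l$.

Let $s_\nu=\nu\tau/(d+2)$ and $J_\nu=[s_\nu,s_{\nu+1}]$, for $0\le\nu\le d+1$. Let $V=\fint v_\star^1$, which is a constant. Fix a smooth $H:\R\to[0,1]$ that vanishes on $(-\infty,0]$ and equals $1$ on $[1/2,\infty)$. Set
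\[
\varsigma(x,t)=\sin\frac{2\pi(x_1-Vt)}L,\qquad\eta_\nu=H\Big(\frac{t-s_\nu}{\tau^2}-\varsigma\Big)\,H\Big(\frac{s_{\nu+1}-t}{\tau^2}+\varsigma\Big),
\]
omitting the first factor when $\nu=0$ and the second when $\nu=d+1$. For small $\tau$ these cutoffs have the following properties.
\begin{itemize}
\item[(C1)] $\eta_\nu\eta_{\nu'}=0$ for $\nu\ne\nu'$, and $\|\eta_\nu\|_N\lesssim1$.
\item[(C2)] $\eta_\nu(\cdot,t)\equiv\mathbf 1_{J_\nu}(t)$, unless $t$ is within $2\tau^2$ of one of $s_1,\dots,s_{d+1}$.
\item[(C3)] $\frac13\le\sum_\nu\fint\eta_\nu^2\le1$ at every time.
\end{itemize}
The first two are clear from the definition. For (C3), it suffices to consider $t$ within $2\tau^2$ of some $s_\nu$ with $1\le\nu\le d+1$. If $t\ge s_\nu$, then $\eta_\nu=1$ on $\{\varsigma\le-1/2\}$. If $t\le s_\nu$, then $\eta_{\nu-1}=1$ on $\{\varsigma\ge1/2\}$. Each of these sets fills a third of the torus.

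\subsection{The slow correction}\label{s:slow}
Write $D_t=\partial_t+v_\star\cdot\nabla$. Let $F$ be a symmetric field on $\T^n_L\times J$ whose spatial derivatives are all bounded, and put
\[
\langle F\rangle_N=\frac1\tau\int_J\|F(t)\|_N\,dt .
\]
We associate to $F$ a new field $\TT F$, in four steps.

\smallskip
\emph{Step 1.} We find a symmetric $z$ and scalars $c_1,\dots,c_d$ such that
\begin{equation}\label{control}
D_tz=-F+\sum_{\nu=1}^d\mathbf 1_{J_\nu}c_\nu\,k_\nu\otimes k_\nu,\qquad D_tc_\nu=0,\qquad z(0)=z(\tau)=0 .
\end{equation}
Solve $D_tz^0=F$ with $z^0(0)=0$, and then $D_t\Gamma=0$ with $\Gamma(\tau)=z^0(\tau)$. Define the $c_\nu$ by the expansion $\Gamma=\frac\tau{d+2}\sum_{\nu=1}^dc_\nu k_\nu\otimes k_\nu$, and set
\[
z=-z^0+\sum_{\nu=1}^d|J_\nu\cap[0,t]|\,c_\nu\,k_\nu\otimes k_\nu .
\]
Then \eqref{control} holds. Put $c_0=c_{d+1}=0$ and $y=\Q z$. All these fields are linear in $F$, and by \eqref{transport} and \eqref{Q}
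\begin{equation}\label{lin}
\|c_\nu\|_N+\tau^{-1}\|z\|_N\lesssim\langle F\rangle_N,\qquad\|y\|_N\lesssim\tau\langle F\rangle_{N+2},\qquad\|c_\nu\|_0\le C_n\langle F\rangle_0,
\end{equation}
where $C_n$ depends only on $n$.

\smallskip
\emph{Step 2.} Let $\bar v=v_\star+y$ and $\bar D_t=\partial_t+\bar v\cdot\nabla$. Define vector fields $p_\nu$ and phases $\phi_\nu$ by
\[
\bar D_tp_\nu=p_\nu\cdot\nabla\bar v,\qquad\bar D_t\phi_\nu=0 .
\]
The data are $p_\nu=k_\nu$ and $\phi_\nu=\xi_\nu\cdot x$, imposed at $t=0$ for $\nu\le d$ and at $t=\tau$ for $\nu=d+1$. The function $\phi_\nu-\xi_\nu\cdot x$ is periodic, and hence so is $e^{\mathrm i\mu\phi_\nu}$. Since $\bar D_t\nabla\phi_\nu=-(\nabla\bar v)^T\nabla\phi_\nu$, the quantity $p_\nu\cdot\nabla\phi_\nu$ is transported. Thus
\begin{equation}\label{orth}
p_\nu\cdot\nabla\phi_\nu=0 .
\end{equation}

\smallskip
\emph{Step 3.} Let $\hat e$ be the affine function that agrees with $e$ at the ends of $J$. By \eqref{osc}, $|\hat e-e|\le1/K$. Define
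\begin{equation}\label{b}
b(t)=\frac{\hat e-2M\delta-e_{\bar v}+\sum_\nu\fint\eta_\nu^2c_\nu|p_\nu|^2}{\sum_\nu\fint\eta_\nu^2|p_\nu|^2},\qquad\mathcal W=\sum_\nu\eta_\nu^2(b-c_\nu)\,p_\nu\otimes p_\nu .
\end{equation}
The field $\mathcal W$ is the stress that the waves will produce. The function $b$ is chosen so that
\begin{equation}\label{enW}
e_{\bar v}+\fint\tr\mathcal W=\hat e-2M\delta .
\end{equation}

\smallskip
\emph{Step 4.} With $E_\nu=\eta_\nu^2\,p_\nu\otimes p_\nu-\mathbf 1_{J_\nu}k_\nu\otimes k_\nu$, put
\[
\TT F=R_\star-B(v_\star,z)+y\otimes y+\sum_\nu(b-c_\nu)E_\nu .
\]

By \eqref{newstress}, $\bar v$ solves \eqref{ER} with stress $\bar R=R_\star+D_tz-B(v_\star,z)+y\otimes y$. Inserting \eqref{control}, we obtain
\begin{equation}\label{key}
\bar R+\mathcal W=\TT F-F+b(t)\sum_\nu\mathbf 1_{J_\nu}(t)\,k_\nu\otimes k_\nu .
\end{equation}
The last term does not depend on $x$, so $\Q$ annihilates it. We therefore look for an approximate fixed point of $\TT$.

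\begin{lemma}\label{l:contr}
Suppose that $\langle F\rangle_N+\langle\tilde F\rangle_N\lesssim1$ for every $N$. If $\lambda$ is large, then $\TT F$ and $\TT\tilde F$ are well defined, and for every $N$
\begin{align*}
\|\TT F\|_N&\lesssim1,&\langle\TT F-R_\star\rangle_N&\lesssim\tau,\\
\|\TT F-\TT\tilde F\|_N&\lesssim\langle F-\tilde F\rangle_{N+3},&\langle\TT F-\TT\tilde F\rangle_N&\lesssim\tau\langle F-\tilde F\rangle_{N+3}.
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{star}, \eqref{lin} and \eqref{transport},
\begin{equation}\label{slow}
[\bar v]_\sigma+\|\nabla\bar v\|_N+\|c_\nu\|_N\lesssim1,\qquad\|z\|_N+\|y\|_N+\|p_\nu-k_\nu\|_N+\|\nabla\phi_\nu-\xi_\nu\|_N\lesssim\tau .
\end{equation}
For large $\lambda$ we thus have $\frac12\le|p_\nu|^2\le3$. By (C3), the denominator in \eqref{b} lies in $[\frac16,3]$. An integration by parts gives
\begin{equation}\label{ebar}
e_{\bar v}-e_{v_\star}=-2\fint\nabla v_\star:z+\fint|y|^2=O(\tau).
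\end{equation}
Together with \eqref{gap} and \eqref{star}, this shows $|b|\lesssim1$.

Next, $\|E_\nu\|_N\lesssim1$. By (C2) and \eqref{slow}, $\|E_\nu(t)\|_N\lesssim\tau$ outside a set of times of measure $O(\tau^2)$. Hence $\langle E_\nu\rangle_N\lesssim\tau$. The first two estimates now follow from \eqref{Best} and \eqref{slow}.

Mark with a tilde the objects built from $\tilde F$, and put $\rho_N=\langle F-\tilde F\rangle_{N+3}$. By linearity and \eqref{lin},
\[
\|c_\nu-\tilde c_\nu\|_N\lesssim\rho_N,\qquad\|z-\tilde z\|_{N+1}+\|y-\tilde y\|_{N+1}\lesssim\tau\rho_N .
\]
The difference $p_\nu-\tilde p_\nu$ has zero data and solves
\[
\bar D_t(p_\nu-\tilde p_\nu)=(p_\nu-\tilde p_\nu)\cdot\nabla\bar v+\tilde p_\nu\cdot\nabla(y-\tilde y)-(y-\tilde y)\cdot\nabla\tilde p_\nu .
\]
So \eqref{transport} gives $\|p_\nu-\tilde p_\nu\|_N+\|E_\nu-\tilde E_\nu\|_N\lesssim\tau^2\rho_N$. From \eqref{b} and the identity in \eqref{ebar} we then get $|b-\tilde b|\lesssim\rho_0$. Finally,
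\begin{align*}
\TT F-\TT\tilde F={}&-B(v_\star,z-\tilde z)+(y\otimes y-\tilde y\otimes\tilde y)+\sum_\nu(\tilde b-\tilde c_\nu)(E_\nu-\tilde E_\nu)\\
&+\sum_\nu(b-\tilde b-c_\nu+\tilde c_\nu)E_\nu .
\end{align*}
The first line is $O(\tau\rho_N)$ in $\|\cdot\|_N$. The second is $O(\rho_N)$ in $\|\cdot\|_N$ and $O(\tau\rho_N)$ in $\langle\cdot\rangle_N$.
\end{proof}

Set $F_0=R_\star$ and $F_{j+1}=\TT F_j$, for $j\le j_*:=\lceil1/\alpha\rceil$. By induction on $j$, for every $N$,
\[
\|F_j\|_N\lesssim1,\qquad\langle F_j-R_\star\rangle_N\lesssim\tau,\qquad\langle F_{j+1}-F_j\rangle_N\lesssim\tau^{j+1}.
\]
The loss of derivatives is harmless, because \eqref{star} controls derivatives of every order and the number of steps is fixed. From now on $F=F_{j_*}$, and $z,y,\bar v,\bar R,c_\nu,p_\nu,\phi_\nu,b,\mathcal W$ are built from this $F$. Lemma \ref{l:contr} gives
\begin{equation}\label{residual}
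\|\TT F-F\|_0\lesssim\langle F_{j_*}-F_{j_*-1}\rangle_3\lesssim\tau^{j_*}\le\lambda^{-1}.
\end{equation}

We can now choose $M$. Whatever its value, for large $\lambda$ we have $\langle F\rangle_0\le3$, and so $|c_\nu|\le3C_n$. By \eqref{gap}, \eqref{star} and \eqref{ebar}, the numerator in \eqref{b} is then at least $M/2-2M/25-1-9C_n$. We fix $M=M(n)$ so large that this exceeds $M/4$ and that $M/12\ge3C_n+1$. Then
\begin{equation}\label{positive}
1\le b-c_\nu\lesssim1 .
\end{equation}

\subsection{The fast oscillation}
Put $A_\nu=\eta_\nu\sqrt{2(b-c_\nu)}$ and $q_\nu=\nabla\phi_\nu/|\nabla\phi_\nu|^2$. We claim that
\begin{equation}\label{amp}
\|A_\nu\|_N+\|p_\nu\|_N+\|q_\nu\|_N\lesssim1,\qquad\|\bar D_tA_\nu\|_0+\|\bar D_tp_\nu\|_0+\|\bar D_tq_\nu\|_0\lesssim\tau^{-2}.
\end{equation}
The spatial bounds follow from (C1), \eqref{slow} and \eqref{positive}. The equations for $p_\nu$, $\nabla\phi_\nu$ and $c_\nu$ show that $\bar D_tp_\nu$, $\bar D_tq_\nu$ and $\bar D_tc_\nu=y\cdot\nabla c_\nu$ are $O(1)$.

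The function $\bar v^1-V$ has mean zero and bounded gradient, so it is $O(L)$. Therefore $|\bar D_t\varsigma|\le2\pi|\bar v^1-V|/L\lesssim1$, and $|\bar D_t\eta_\nu|\lesssim\tau^{-2}$.

It remains to bound $\dot b$. By \eqref{control} we have $\|\bar R\|_0\lesssim1$, so $|\frac d{dt}e_{\bar v}|\lesssim1$ by \eqref{energyid}. Also $|\frac d{dt}\hat e|\le\tau^{-1}$, and $\frac d{dt}\fint f=\fint\bar D_tf$ for any $f$. Differentiating \eqref{b} gives $|\dot b|\lesssim\tau^{-2}$, which completes the proof of \eqref{amp}.

Define
\begin{gather*}
w_o=\sum_\nu A_\nu\,p_\nu\sin(\mu\phi_\nu),\qquad Z^\pm=-\frac1\mu\sum_\nu A_\nu\cos(\mu\phi_\nu)\,(p_\nu\otimes q_\nu\pm q_\nu\otimes p_\nu),\\
w=\Q Z^+,\qquad v'=\bar v+w .
\end{gather*}
By \eqref{orth} and $q_\nu\cdot\nabla\phi_\nu=1$, we have $\diver Z^\pm=w_o+r^\pm$, where $r^\pm$ collects the terms in which the derivative does not fall on the cosine. From \eqref{amp}, interpolation and $\bar D_t\phi_\nu=0$,
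\begin{equation}\label{fast}
\|w_o\|_s\lesssim\lambda^s,\qquad\|Z^\pm\|_s+\|r^\pm\|_s\lesssim\lambda^{s-1}\quad(0\le s\le1),\qquad\|\bar D_tZ^+\|_0\lesssim\lambda^{2\alpha-1}.
\end{equation}
Since $Z^-$ is antisymmetric, $\Q Z^-=\diver Z^-$. Hence $w-w_o=r^-+\Q(Z^+-Z^-)$, and $\diver(Z^+-Z^-)=r^+-r^-$. By \eqref{Q},
\begin{equation}\label{corr}
\|w-w_o\|_s\lesssim\lambda^{s-1}\qquad\text{for }s\in\{\alpha,\sigma\}.
\end{equation}
This proves $\|v'-v_\star\|_0\lesssim1$ and $[v']_\sigma\lesssim\lambda^\sigma$.

At either end $t_i$ of the window, $z=0$ and only one cutoff is nonzero. That cutoff equals $1$, and its index $\nu\in\{0,d+1\}$ has $p_\nu=\ee_1$, $\phi_\nu=x_2$ and $c_\nu=0$. So $b=a_i^2$ and $w=a_i\Sigma$ at that time, which is \eqref{ends}.

\subsection{The final Reynolds stress and conclusions}
By (C1), $w_o\otimes w_o=\mathcal W+G$, where
\[
G=-\frac12\sum_\nu A_\nu^2\,p_\nu\otimes p_\nu\cos(2\mu\phi_\nu).
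\]
By \eqref{orth},
\[
\diver G=-\frac12\sum_\nu\diver(A_\nu^2\,p_\nu\otimes p_\nu)\cos(2\mu\phi_\nu).
\]
So each component of $G$ and of $\diver G$ is a finite sum of functions $g=f\cos(2\mu\phi_\nu)$ with $\|f\|_N\lesssim1$. Such a function can be written as
\[
g=\diver g_1+g_0,\qquad g_1=\frac{fq_\nu}{2\mu}\sin(2\mu\phi_\nu),\qquad g_0=-\frac{\diver(fq_\nu)}{2\mu}\sin(2\mu\phi_\nu),
\]
with $\|g_0\|_s+\|g_1\|_s\lesssim\lambda^{s-1}$ for $0\le s\le1$. Thus $|\fint g|+\|S_0g\|_0\lesssim\lambda^{-1}$, and $\|P_jg\|_0\lesssim2^{j(1-\alpha)}\lambda^{\alpha-1}$ for $j\ge1$. Since $\RR$ has degree $-1$, we conclude that
\begin{equation}\label{G}
\Big|\fint G\Big|+\|S_0G\|_0+\|\RR(1-S_0)\diver G\|_0\lesssim\lambda^{\alpha-1}.
\end{equation}

Apply \eqref{newstress} to $(\bar v,\bar R)$ and $Z^+$, and use \eqref{key}. This shows that $v'$ solves \eqref{ER} with
\[
R'=(\TT F-F)+\bar D_tZ^+-B(\bar v,Z^+)+(w\otimes w-w_o\otimes w_o)+S_0G+\RR(1-S_0)\diver G .
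\]
The first term is bounded by \eqref{residual} and the second by \eqref{fast}. By \eqref{Best} and \eqref{slow}, $\|B(\bar v,Z^+)\|_0\lesssim\|Z^+\|_\alpha\lesssim\lambda^{\alpha-1}$. The remaining terms are $O(\lambda^{\alpha-1})$ by \eqref{corr} and \eqref{G}. Hence $\|R'\|_0\lesssim\lambda^{2\alpha-1}$.

For the energy, note that $\fint\bar v\cdot w=-\fint\nabla\bar v:Z^+=O(\lambda^{-1})$. By \eqref{corr}, \eqref{G} and \eqref{enW},
\[
e_{v'}=e_{\bar v}+\fint\tr\mathcal W+O(\lambda^{\alpha-1})=e-2M\delta+O(\lambda^{\alpha-1}).
\]

It remains to prove \eqref{nondeg}. We may assume $|\zeta|=1$. Every coordinate vector occurs among $\xi_1,\dots,\xi_d$, so we can pick $\nu$ with $|\xi_\nu\cdot\zeta|\ge n^{-1/2}$. Let $t'$ be the midpoint of $J_\nu$. At that time only the $\nu$th wave is present, and $\eta_\nu\equiv1$.

Since $\nabla\phi_\nu=\xi_\nu+O(\tau)$, there is $x'$ with $|x'-x|\le1$ and $\sin(\mu\phi_\nu(x',t'))=1$. Put $h=\pi\zeta/(\mu\,\xi_\nu\cdot\zeta)$, so that $|h|\lesssim\lambda^{-1}$. For $j=0,1,2$ we have $\mu\phi_\nu(x'+jh,t')=\mu\phi_\nu(x',t')+j\pi+O(\tau)$. By \eqref{slow}, \eqref{amp} and \eqref{corr},
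\[
v'(x'+jh,t')=\bar v(x',t')+(-1)^j(A_\nu p_\nu)(x',t')+O(\tau+\lambda^{\alpha-1}).
\]
By \eqref{positive}, $|A_\nu p_\nu|\ge1$ at time $t'$. So $|\Delta_h\Delta_hv'(x',t')|\ge3$ for large $\lambda$. This completes the proof of Lemma \ref{l:active}. \qed

\section{Final comments}

Section 6 of \cite{DT} explains why an iteration with frequencies $a^{b^q}$, $b>1$, cannot start from the mollification of a general $C^\theta$ or little H\"older solution and stay close to it in $C^\theta$. Mollification at scale $\ell$ gives a stress of order $\ell^{2\theta}$ and a $C^\sigma$ seminorm of order $\ell^{\theta-\sigma}$, with no power of $\ell$ to spare. These are exactly the bounds \eqref{A1} with $U=\omega\ell^\theta$, so Proposition \ref{p:main} applies to them directly. The size of the perturbation is proportional to $\omega$, and $\omega$ can be taken small for little H\"older solutions. Theorems \ref{t:shear} and \ref{t:isolated} show that, outside that class, no other scheme could succeed in general.

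The conjecture is stated in \cite{IO16} for the class $C_tC_x^\theta$, and in \cite{DT} for the space-time H\"older class. The flow in Theorem \ref{t:shear} is stationary, and the theorem holds on every time interval. So the counterexample persists if one requires strong continuity in time with values in $C^\theta$, or if convergence is taken to be only locally uniform in time.

We prove nothing about the existence of dissipative solutions at $\theta=1/3$, since our ratio $K$ tends to infinity as $\beta\to1/3$. Nor do we treat the analogous typicality questions in the Besov spaces $B^\theta_{3,\infty}$, which are discussed in \cite{Is13,IO16}. Lemma \ref{l:rigid} is pointwise and does not apply to those spaces.

\appendix
\section{Time estimates for the velocity and the energy}

The estimates below are essentially known; see \cite{Is13,CD} and \cite[Proposition A.1]{DT}. We prove them in the form used above.

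\begin{prop}\label{p:time}
Let $\theta\in(0,1)$ and $u,v\in C_\theta$. Then
\[
\|u-v\|_{C^\theta(\T^n\times I)}\lesssim(1+\|u\|_\theta+\|v\|_\theta)\,\|u-v\|_\theta .
\]
\end{prop}

\begin{proof}
Let $w=u-v$ and $G=w\otimes u+v\otimes w$, so that $\partial_tw=-\Q G$. For $j\in\Z$,
\[
\|\partial_tS_jw\|_0\le\sum_{i\le j}\|P_i\Q G\|_0\lesssim2^{j(1-\theta)}[G]_\theta,\qquad\|w-S_jw\|_0\lesssim2^{-j\theta}[w]_\theta .
\]
Choosing $2^{-j}\simeq|t-s|$, we obtain $|w(x,t)-w(x,s)|\lesssim([w]_\theta+[G]_\theta)|t-s|^\theta$. Finally, $[G]_\theta\lesssim(\|u\|_\theta+\|v\|_\theta)\|w\|_\theta$.
\end{proof}

\begin{prop}\label{p:energy}
Let $\theta\in(0,1/3)$ and $v\in C_\theta$. Then $\|e_v\|_0\le\|v\|_0^2$ and $[e_v]_{\theta^*}\lesssim[v]_\theta^{2/(1-\theta)}$. Moreover, $v\mapsto e_v$ maps $c_\theta$ continuously into $c^{\theta^*}(I)$.
\end{prop}

\begin{proof}
Apply \eqref{energyid} to $(v_\ell,\mathcal C_\ell(v))$ and use \eqref{moll}. For every $\ell>0$ this gives
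\[
|e_v(t)-e_v(s)|\lesssim[v]_{\theta,\ell}^2\,\ell^{2\theta}+|t-s|\,[v]_{\theta,\ell}^3\,\ell^{3\theta-1}.
\]
The choice $\ell^{1-\theta}=[v]_\theta|t-s|$ yields the bound on $[e_v]_{\theta^*}$; the case $[v]_\theta=0$ is trivial. The choice $\ell^{1-\theta}=|t-s|$ yields
\[
[e_v]_{\theta^*,r}\lesssim[v]_{\theta,\rho}^2+[v]_{\theta,\rho}^3,\qquad\rho=r^{1/(1-\theta)}.
\]
Hence $e_v\in c^{\theta^*}(I)$ when $v\in c_\theta$.

If $v_k\to v$ in $c_\theta$, then $e_{v_k}\to e_v$ uniformly and $[v_k]_{\theta,\rho}\to[v]_{\theta,\rho}$. Since
\[
[e_{v_k}-e_v]_{\theta^*}\le[e_{v_k}]_{\theta^*,r}+[e_v]_{\theta^*,r}+2r^{-\theta^*}\|e_{v_k}-e_v\|_0,
\]
we conclude by letting $k\to\infty$ and then $r\to0$.
\end{proof}

\end{document}
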